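\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\G{\mathcal{G}}
\def\cQ{\mathcal{Q}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\Sph{\mathbb{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Global solutions with polynomial growth]{Classification of global solutions to the thin obstacle problem with polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin obstacle problem, Signorini problem, global solution, Liouville theorem}
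\subjclass[2020]{35R35, 35B08, 35B53}

\begin{document}

\begin{abstract}
We classify all global solutions to the thin obstacle problem with polynomial growth, with no assumption on the contact set or on the positivity set. For odd $m$, the solutions growing at most like $|X|^m$ correspond bijectively to the polynomials of degree less than $m$ on the thin space. Each of them is determined by finitely many derivatives at a single point.

As a consequence, the contact set of any solution with quadratic growth is an ellipsoid, a paraboloid, or a degenerate limit of these.
\end{abstract}

\maketitle

\section{Introduction}

Which solutions of a free boundary problem exist in the whole space? For the \emph{classical obstacle problem} the answer is known. Compact contact sets with nonempty interior are ellipsoids \cite{DF86,FS86}. Unbounded ones were treated in the plane in \cite{Sak81}, in high dimensions in \cite{ESW23}, and in general by Eberle, Figalli and Weiss \cite{EFW25}: they are half-spaces, paraboloids, or cylinders over ellipsoids or paraboloids.

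\medskip

This paper concerns the same question for the \emph{thin obstacle problem}. Throughout, $n\ge2$ and $X=(x,y)\in\R^n\times\R$. A \emph{global solution} is a continuous function $u$ with
\begin{equation}\label{eq:TOP}
\left\{
\begin{array}{rcll}
u&\ge&0&\quad\text{on}\quad\{y=0\},\\
\Delta u&=&0&\quad\text{in}\quad\R^{n+1}\setminus\{y=0,\ u=0\},\\
\Delta u&\le&0&\quad\text{in}\quad\R^{n+1},\\
u(x,y)&=&u(x,-y)&\quad\text{in}\quad\R^{n+1}.
\end{array}
\right.
\end{equation}
We identify the thin space $\{y=0\}$ with $\R^n$. It splits into the \emph{contact set} $\Lambda(u)=\{u(\cdot,0)=0\}$ and the \emph{positivity set} $\{u(\cdot,0)>0\}$. We also write
\[
f_u(x):=-\lim_{y\downarrow0}\partial_yu(x,y)\ge0 .
\]
See \cite{PSU12,Fer22} for background.

Eberle, Ros-Oton and Weiss \cite{ERW21} described the solutions of polynomial growth with compact contact set by a harmonic polynomial at infinity. Eberle and Yu \cite{EY24} showed that, for quadratic growth, such contact sets are ellipsoids. Fern\'andez-Real and Yu \cite{FY25} considered the opposite case, in which the positivity set is bounded, and described these solutions by an expansion $u=-|y|q+o(1)$ with $q$ a polynomial. They conjectured that for cubic growth a bounded positivity set is an ellipsoid, and Kitano \cite{Kit26} recently proved this.

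In all of these classifications one of the two sets is bounded. The solution, or its odd reflection, is then harmonic near infinity, and this is the source of the polynomial. In general no polynomial expansion exists. The blow-down can be any homogeneous solution, and not even the possible degrees of these are known; see \cite{FrS24} and the references there.

\medskip

Here we remove the boundedness assumption, for every order of growth and in every dimension.

\subsection{Global solutions with polynomial growth}
For an integer $m\ge2$, let $\G_m$ be the set of global solutions that satisfy, as $|X|\to\infty$,
\[
u(X)=O(|X|^m)\quad\text{if $m$ is odd},\qquad\qquad u(X)=o(|X|^m)\quad\text{if $m$ is even}.
\]
We give $\G_m$ the topology of locally uniform convergence. Every solution with polynomial growth belongs to some $\G_m$. Let
\[
\cQ_m:=\{q\ \text{polynomial in }\R^{n+1}:\ \deg q\le m-1,\ q\text{ is even in }y,\ \Delta(yq)=0\}.
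\]
Restriction to the thin space identifies $\cQ_m$ with the space of all polynomials in $\R^n$ of degree at most $m-1$. Its dimension is $d:=\binom{n+m-1}{n}$.

The trace of a solution may grow too fast to have a Poisson integral, so we renormalize the kernel. Let $K(X,z)=c_n|y|\,(|x-z|^2+y^2)^{-\frac{n+1}2}$ be the Poisson kernel. For $z\in\R^n\setminus\{0\}$, let $K_m(\cdot,z)$ be the Taylor polynomial of degree $m$ of $K(\cdot,z)|_{\{y\ge0\}}$ at $X=0$, extended evenly in $y$. Set
\begin{equation}\label{eq:E}
\cE_m[g](X):=\int_{\R^n}\Big(K(X,z)-\frac{|z|^b}{1+|z|^b}\,K_m(X,z)\Big)g(z)\,dz,\qquad b:=n+2m-1 .
\end{equation}
If $g$ is continuous and $g=O(|z|^m)$, this is a harmonic extension of $g$ to $\{y\neq0\}$ (see Lemma~\ref{lem:rep}). Our main result is the following.

\begin{thm}\label{thm:main}
Let $n,m\ge2$. For every $u\in\G_m$ there is exactly one $q=q_u\in\cQ_m$ such that
\begin{equation}\label{eq:rep}
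u=-|y|\,q+\cE_m[u(\cdot,0)].
\end{equation}
Conversely, for every $q\in\cQ_m$ there is exactly one $u\in\G_m$ for which \eqref{eq:rep} holds.

The map $u\mapsto q_u$ is a homeomorphism from $\G_m$ onto $\cQ_m\cong\R^d$, and the norms of $u$ and $q_u$ in $L^2(\partial B_1)$ are comparable, with constants depending only on $n$ and $m$.
\end{thm}

Suppose that the positivity set is bounded. Then the term containing $K_m$ contributes an element of $|y|\cQ_m$ to \eqref{eq:rep}, and the term containing $K$ tends to zero at infinity. So \eqref{eq:rep} becomes the expansion of \cite[Theorem 1.1]{FY25}. In that theorem the negative set of the polynomial on the thin space must be bounded, whereas in Theorem~\ref{thm:main} every $q$ is allowed.

\begin{rem}
It is also asserted in \cite[Theorem 1.1]{FY25} that $u+|y|q\to0$, with $\{q(\cdot,0)<0\}$ bounded, forces the positivity set to be bounded. The proof uses a positive lower bound for $q$ near infinity, and some hypothesis of this kind is needed. Take $q(x,0)=x_1^2(|x|^2-1)$. If the positivity set were bounded, $u+|y|q$ would be the Poisson integral of a compactly supported $g\ge0$, with $g\not\equiv0$ because $-|y|q$ is not a solution. At distant points of $\{x_1=0\}$ we would get $f_u(x)=-c_n\int g(z)|x-z|^{-n-1}dz<0$, which is impossible. The results of \cite{FY25} are not used in our proofs.
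\end{rem}

\subsection{Solutions with a prescribed Taylor polynomial}
The same solutions can be classified by local data.

\begin{thm}\label{thm:jets}
Let $n,m\ge2$, and let $P$ be a polynomial in $\R^n$ of degree at most $m-1$ with $P(0)>0$. Then:
\begin{enumerate}[(i)]
\item There is exactly one $u\in\G_m$ with $u(x,0)=P(x)+O(|x|^m)$ as $x\to0$.
\item There is exactly one $u\in\G_m$ with $f_u(x)=P(x)+O(|x|^m)$ as $x\to0$.
\end{enumerate}
In both cases $u$ depends continuously on $P$. Every nonzero $u\in\G_m$ is a translate of one of these solutions.
\end{thm}

The distinction between odd and even $m$ cannot be dropped: for even $m$, the solutions $1$ and $1+\re(x_1+iy)^m$ both satisfy (i) with $P=1$.

\subsection{Quadratic and cubic growth}
For quadratic growth the classification becomes explicit. The next theorem removes the compactness assumption from \cite{EY24}, and is the counterpart of \cite{EFW25} for the thin obstacle problem.

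\begin{thm}\label{thm:quad}
Let $n\ge2$ and let $u$ be a global solution with $u=O(|X|^2)$. Then either $u$ is a harmonic polynomial, or
\begin{equation}\label{eq:quad}
f_u=\sqrt{Q_+}\qquad\text{and}\qquad\Lambda(u)=\{Q\ge0\}
\end{equation}
for a concave polynomial $Q$ in $\R^n$ of degree at most two that is positive somewhere. Each such $Q$ comes from exactly one solution with $u=O(|X|^2)$.

In particular, $\Lambda(u)$ is empty, an affine subspace, a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.
\end{thm}

For cubic growth, the conclusion of \cite[Theorem 1.2]{Kit26} follows from a condition at one point.

\begin{cor}\label{cor:cubic}
Let $n\ge2$ and $u\in\G_3$. Suppose that the Hessian of $u(\cdot,0)^{2/3}$ is negative semidefinite at some point of the positivity set. Then $u(\cdot,0)=Q_+^{3/2}$ for a concave polynomial $Q$ of degree at most two, and every such $Q$ that is positive somewhere occurs.

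In particular, if the positivity set has a bounded connected component, then the positivity set is an ellipsoid.
\end{cor}

These two explicit families do not exhaust $\G_3$. The solution given by Theorem~\ref{thm:jets}(i) for $P=1+x_1^2-x_2^2$ belongs to neither of them. For general $m$ our results parametrize the solutions without giving formulas for them, and they do not decide which homogeneities occur.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} recalls standard facts. Section~\ref{sec:liouville} contains the key step, a Liouville theorem for differences of solutions. Such a difference $w$ satisfies $w\,\partial_yw\ge0$ on the thin space. We show that, after renormalization, the half-Laplacian is a positive operator for the weight $|x|^{1-n-2m}$ when $m$ is an integer, and this gives the opposite sign. Weighted positivity of fractional Laplacians was studied, for other weights and following work of Maz'ya, by Eilertsen \cite{Eil00}.

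Section~\ref{sec:rep} proves \eqref{eq:rep} and the uniqueness in Theorem~\ref{thm:main}. In Section~\ref{sec:exist} we construct solutions by a degree argument and complete the proofs of Theorems~\ref{thm:main} and~\ref{thm:jets}. Theorem~\ref{thm:quad} and Corollary~\ref{cor:cubic} are proved in Section~\ref{sec:low}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $B_r$ for balls in $\R^{n+1}$, $B_r'$ for balls in $\R^n$, and $B_r^+=B_r\cap\{y>0\}$. We set $t_\pm=\max\{\pm t,0\}$ and
\[
\|u\|:=\|u\|_{L^2(\partial B_1)}.
\]
On the thin space, $\partial_y$ denotes the derivative from above. Let $\cH_m$ be the space of harmonic polynomials in $\R^{n+1}$ that are even in $y$ and have degree at most $m-1$. Like $\cQ_m$, it is identified by restriction with the polynomials in $\R^n$ of degree at most $m-1$.

\subsection{Regularity and frequency}
The following facts can be found in \cite{AC04,ACS08,PSU12,Fer22}. A solution in $B_1$ satisfies
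\[
\|u\|_{C^{1,1/2}(\overline{B^+_{1/2}})}\le C\|u\|_{L^2(B_1)},\qquad \Delta u=-2f_u\,\delta_{\{y=0\}},\qquad u(\cdot,0)\,f_u=0 .
\]
Locally uniform limits of solutions are solutions, and the convergence is $C^1_{\rm loc}$ in $\{y\ge0\}$. If $u$ and $v$ are solutions and $w=u-v$, then
\begin{equation}\label{eq:sign}
w\,\partial_yw=uf_v+vf_u\ge0\qquad\text{on }\{y=0\}.
\end{equation}
A solution is harmonic near a thin point where $u>0$. Near a thin point where $f_u>0$ it vanishes on the thin space, and its odd reflection is harmonic. If $u$ and $f_u$ both vanish on an open subset of the thin space, then $u\equiv0$ by unique continuation.

Solutions satisfy the Rellich identity
\begin{equation}\label{eq:rellich}
\frac{d}{dr}\int_{B_r}|\nabla u|^2=\frac{n-1}{r}\int_{B_r}|\nabla u|^2+2\int_{\partial B_r}(\partial_\nu u)^2 .
\end{equation}
For $u\not\equiv0$, Almgren's frequency $N(r,u)=r\int_{B_r}|\nabla u|^2\big/\int_{\partial B_r}u^2$ is nondecreasing in $r$. It is identically $\lambda$ if and only if $u$ is $\lambda$-homogeneous, and $\frac{d}{dr}\log\big(r^{-n}\int_{\partial B_r}u^2\big)=2N(r,u)/r$.

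Let $\cS_\gamma$ be the set of global solutions with $u=O(|X|^\gamma)$ at infinity. By the above, a nonzero global solution belongs to $\cS_\gamma$ if and only if $N(\cdot,u)\le\gamma$, and then
\begin{equation}\label{eq:growth}
|u(X)|+(1+|X|)|\nabla u(X)|\le C(n,\gamma)\,\|u\|\,(1+|X|)^\gamma .
\end{equation}
If $u_k$ are solutions in $B_{R_k}$, with $R_k\to\infty$, $N(\cdot,u_k)\le\gamma$ and $\|u_k\|$ bounded, then a subsequence converges to an element of $\cS_\gamma$. In particular, $\cS_\gamma$ is closed and $\{u\in\cS_\gamma:\|u\|\le1\}$ is compact.

\subsection{Blow-downs of integer degree}
The next lemma is known \cite{GP09,FRS20}.

\begin{lem}\label{lem:blowdown}
Let $u\in\cS_m$ with $m\in\N$, and let $u_\infty$ be a limit of $r_k^{-m}u(r_k\,\cdot)$ with $r_k\to\infty$. Then $u_\infty$ is $m$-homogeneous. It is a harmonic polynomial if $m$ is even, and it vanishes on the thin space if $m$ is odd. Consequently,
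\begin{equation}\label{eq:trace}
u(x,0)=o(|x|^m)\quad\text{as }|x|\to\infty,\qquad\text{for every }u\in\G_m .
\end{equation}
\end{lem}

\begin{proof}
If $u_\infty\not\equiv0$, then $N(r,u)\to m$ as $r\to\infty$, and so $N(\cdot,u_\infty)\equiv m$. For an $m$-homogeneous harmonic polynomial $\phi$, Green's identity in $B_1^+$ gives $\int_{B_1'}(u_\infty\partial_y\phi+\phi f_{u_\infty})=0$. For even $m$, choose $\phi=|x|^m$ and $\partial_y\phi=0$ on the thin space, to get $f_{u_\infty}=0$. For odd $m$, choose $\phi=0$ and $\partial_y\phi=|x|^{m-1}$ there, to get $u_\infty(\cdot,0)=0$.
\end{proof}

\section{A Liouville theorem for differences of solutions}\label{sec:liouville}

For $\ell\in\{0,1,2,\dots\}$ define
\begin{equation}\label{eq:sigma}
\sigma_\ell(\lambda):=2\,\frac{\Gamma(\xi+\frac12)\,\Gamma(\eta+\frac12)}{\Gamma(\xi)\,\Gamma(\eta)},\qquad\xi=\frac{\ell-\lambda}{2},\quad\eta=\frac{\ell+\lambda+n-1}{2}.
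\end{equation}
This is the well-known Mellin symbol of the half-Laplacian (compare \cite{DKK17}). We use it in the following form.

\begin{lem}\label{lem:symbol}
Let $\lambda\in\mathbb C\setminus\Z$ with $\re\lambda>0$. Let $\Phi$ be $\lambda$-homogeneous, harmonic in $\{y>0\}$, and $C^1$ in $\{y\ge0\}\setminus\{0\}$. Then, for every homogeneous harmonic polynomial $Y$ of degree $\ell$ in $\R^n$,
\[
-\int_{\Sph^{n-1}}\partial_y\Phi(e,0)\,Y(e)\,de=\sigma_\ell(\lambda)\int_{\Sph^{n-1}}\Phi(e,0)\,Y(e)\,de .
\]
\end{lem}

\begin{proof}
In the coordinates $x\in B_1'$, the Laplacian of the upper unit hemisphere is $\Delta_{\Sph}=\Delta_x-(x\cdot\nabla)^2-(n-1)\,x\cdot\nabla$. Comparing coefficients shows that
\[
\Psi=Y(x)\,{}_2F_1\big(\xi,\eta;\ell+\tfrac n2;|x|^2\big)
\]
solves $\Delta_\Sph\Psi+\lambda(\lambda+n-1)\Psi=0$, which is also the equation for $\Phi$. We have $\ell+\frac n2-\xi-\eta=\frac12$ and $1-|x|^2=y^2$. Gauss's connection formula therefore shows that $\Psi$ is smooth up to the equator, where
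\[
\Psi=\frac{\sqrt\pi\,\Gamma(\ell+\frac n2)}{\Gamma(\xi+\frac12)\Gamma(\eta+\frac12)}\,Y,\qquad
-\partial_y\Psi=\frac{2\sqrt\pi\,\Gamma(\ell+\frac n2)}{\Gamma(\xi)\Gamma(\eta)}\,Y .
\]
Apply Green's identity to $\Phi$ and $\Psi$ on the hemisphere.
\end{proof}

Fix an integer $m\ge2$. We call $\ell$ \emph{resonant} if $\ell\in\{m,m-2,m-4,\dots\}$. In that case $\sigma_\ell$ has a simple zero at $m$, and we set $a_\ell:=-\sigma_\ell'(m)$. For all other $\ell$ we set $a_\ell:=0$.

\begin{lem}\label{lem:positive}
The following hold.
\begin{enumerate}[(i)]
\item $\re\sigma_\ell(m+i\tau)>0$ for all $\ell$ and all real $\tau\ne0$.
\item $a_\ell>0$ if $\ell$ is resonant.
\item There is $\eps_0>0$ such that, for all $\ell$, all $\tau\in\R$ and all $0<\eps<\eps_0$,
\[
\omega_{\ell,\eps}(\tau):=\re\sigma_\ell(m+\eps+i\tau)+\tfrac32a_\ell\,\eps\ge0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $\sigma_\ell(\bar\lambda)=\overline{\sigma_\ell(\lambda)}$, it is enough to consider $\im\lambda\ge0$. The product formula for $\Gamma$ gives
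\[
\sigma_\ell(\lambda)=\lim_{J\to\infty}2J\prod_{k=0}^J\frac{\lambda-\ell-2k}{\lambda-\ell-2k-1}\cdot\frac{\lambda+\ell+n+2k-1}{\lambda+\ell+n+2k}.
\]
For $\im\lambda>0$ and $j\in\Z$, let $\theta_j(\lambda)=\arg\frac{\lambda-j-1}{\lambda-j}\in(0,\pi)$ be the angle under which $[j,j+1]$ is seen from $\lambda$. Then $\sigma_\ell(\lambda)\ne0$ and
\[
\arg\sigma_\ell=\beta-\alpha,\qquad\text{where}\quad\alpha=\sum_{k\ge0}\theta_{\ell+2k},\quad\beta=\sum_{k\ge0}\theta_{-\ell-n-2k}.
\]
We have $\sum_{j\in\Z}\theta_j=\pi$. If $\re\lambda$ is an integer, reflection in the vertical line through $\lambda$ exchanges the intervals with even and odd $j$. The even and the odd angles then each add up to $\pi/2$, and hence
\begin{equation}\label{eq:angles}
0<\alpha,\beta<\pi/2\qquad\text{if }\re\lambda\in\Z,\ \im\lambda>0 .
\end{equation}
This proves (i). If $\ell$ is resonant, then $\alpha$ and $\beta$ have boundary values $\pi$ and $0$ on $(m,m+1)$. Thus $\sigma_\ell<0$ on that interval, which proves (ii).

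Suppose that $\ell$ is not resonant. Then neither sum contains $\theta_m$. So $\alpha$ and $\beta$ are bounded harmonic functions in the half-strip $\{m<\re\lambda<m+1,\ \im\lambda>0\}$ that vanish on its base. By \eqref{eq:angles} and the maximum principle, they take values in $[0,\pi/2]$. Hence $\re\sigma_\ell\ge0$ in the half-strip and on its base.

It remains to prove (iii) for each of the finitely many resonant $\ell$. Choose $\delta>0$ such that $|\sigma_\ell'(m+\eps+i\tau)|\le\frac32a_\ell$ for $0\le\eps,|\tau|\le\delta$. In this range (iii) follows from (i) by integrating in $\eps$. By Stirling's formula, $\sigma_\ell(m+\eps+i\tau)/|\tau|\to1$ as $|\tau|\to\infty$, uniformly for $0\le\eps\le\frac12$. This settles large $|\tau|$. The remaining values of $\tau$ form a compact set on which (i) holds, so they are covered by continuity once $\eps_0$ is small.
\end{proof}

We can now prove the Liouville theorem. Recall that $b=n+2m-1$.

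\begin{prop}\label{prop:liouville}
Let $w$ be harmonic in $\{y>0\}$ and $C^1$ in $\{y\ge0\}$. Let $h$ be an $m$-homogeneous harmonic polynomial, even in $y$. Assume that
\begin{equation}\label{eq:hyp}
|w-h|+|X|\,|\nabla(w-h)|\le C\min\{|X|^m,|X|^{m+\frac12}\}\qquad\text{in }\{y\ge0\},
\end{equation}
and that $w(x,0)=o(|x|^m)$ as $|x|\to\infty$. For $0<\eps<\frac14$ set
\[
I_\eps(w):=-\int_{\R^n}w(x,0)\,\partial_yw(x,0)\,|x|^{-b-2\eps}\,dx .
\]
If $\limsup_{\eps\downarrow0}I_\eps(w)\le0$, then $w\equiv0$.
\end{prop}

\begin{proof}
{\bf Step 1}. We first diagonalize $I_\eps$. Let $\tilde w=w-h$, and for $t\in\R$ and $e\in\Sph^{n-1}$ put
\[
g(t,e)=\exp(-mt)\,\tilde w(\exp(t)e,0),\qquad f(t,e)=-\exp((1-m)t)\,\partial_y\tilde w(\exp(t)e,0).
\]
By assumption, $|g|+|f|\le C\min\{1,\exp(t/2)\}$ and $g(t,e)\to-h(e,0)$ as $t\to+\infty$.

Take an orthonormal basis $\{Y\}$ of real spherical harmonics on $\Sph^{n-1}$, and write $\ell$ for the degree of $Y$. Let $g_Y(t)$, $f_Y(t)$ and $h_Y$ be the coefficients of $g$, $f$ and $h(\cdot,0)$. Note that $h_Y=0$ unless $\ell$ is resonant. The transforms
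\[
\hat g_Y(s)=\int_\R\exp(-st)g_Y(t)\,dt,\qquad\hat f_Y(s)=\int_\R\exp(-st)f_Y(t)\,dt
\]
are holomorphic in the strip $0<\re s<\frac12$. For such $s$, \eqref{eq:hyp} shows that
\[
\Phi(X)=\int_0^\infty r^{-m-s-1}\,\tilde w(rX)\,dr
\]
satisfies the hypotheses of Lemma~\ref{lem:symbol} with $\lambda=m+s$. Therefore
\begin{equation}\label{eq:mellin}
\hat f_Y(s)=\sigma_\ell(m+s)\,\hat g_Y(s).
\end{equation}

Since $\partial_yh=0$ on the thin space, polar coordinates give the absolutely convergent expansion
\[
I_\eps(w)=\sum_Y\int_\R\exp(-2\eps t)\,(g_Y+h_Y)\,f_Y\,dt .
\]
By Plancherel's theorem and \eqref{eq:mellin}, the term of index $Y$ equals $A_Y(\eps)+R_Y(\eps)$, where
\begin{align*}
A_Y(\eps)&=\frac1{2\pi}\int_\R\omega_{\ell,\eps}(\tau)\,|\hat g_Y(\eps+i\tau)|^2\,d\tau,\\
R_Y(\eps)&=-\frac32a_\ell\,\eps\int_\R\exp(-2\eps t)\,g_Y^2\,dt+h_Y\,\sigma_\ell(m+2\eps)\,\hat g_Y(2\eps).
\end{align*}

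\smallskip\noindent{\bf Step 2}. By Lemma~\ref{lem:positive}(iii), $A_Y(\eps)\ge0$ for all $Y$ when $\eps<\eps_0$. Also, $R_Y=0$ unless $\ell$ is resonant, which happens for finitely many $Y$. For these, the behavior of $g_Y$ at $\pm\infty$ gives, as $\eps\downarrow0$,
\[
\eps\int_\R\exp(-2\eps t)\,g_Y^2\,dt\to\frac{h_Y^2}2,\qquad2\eps\,\hat g_Y(2\eps)\to-h_Y,\qquad\frac{\sigma_\ell(m+2\eps)}{2\eps}\to-a_\ell .
\]
Hence $R_Y(\eps)\to(-\frac34+1)a_\ell h_Y^2$, and
\[
I_\eps(w)=\sum_YA_Y(\eps)+\frac14\sum_Ya_\ell h_Y^2+o(1).
\]
The assumption on $I_\eps(w)$ now forces $h=0$, and $A_Y(\eps)\to0$ for every $Y$.

\smallskip\noindent{\bf Step 3}. By Lemma~\ref{lem:positive}(i), for each $\ell$ the function $\omega_{\ell,\eps}$ has a positive lower bound on $[1,2]$, uniformly for small $\eps$. Thus
\[
\int_1^2|\hat g_Y(\eps+i\tau)|^2\,d\tau\to0\qquad\text{as }\eps\downarrow0 .
\]
Extend $\hat g_Y$ by zero to $\{\re s\le0,\ 1<\im s<2\}$. The extension is locally in $L^2$ and solves the Cauchy--Riemann equations weakly across $\{\re s=0\}$. It is therefore holomorphic, and so $\hat g_Y\equiv0$. By \eqref{eq:mellin}, also $\hat f_Y\equiv0$. Hence $w$ and $\partial_yw$ vanish on the thin space, and $w\equiv0$.
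\end{proof}

As a first consequence we obtain the uniqueness in Theorem~\ref{thm:jets}.

\begin{cor}\label{cor:unique}
Let $u,v\in\cS_m$ satisfy $(u-v)(x,0)=o(|x|^m)$ as $|x|\to\infty$. By \eqref{eq:trace}, this is automatic if $u,v\in\G_m$. Suppose that one of the following holds:
\begin{enumerate}[(i)]
\item $u(0)>0$, and $(u-v)(x,0)=O(|x|^m)$ as $x\to0$;
\item $f_u(0)>0$, and $f_u(x)-f_v(x)=O(|x|^m)$ as $x\to0$.
\end{enumerate}
Then $u=v$.
\end{cor}

\begin{proof}
Let $w=u-v$. In case (i), $w$ is harmonic and even near the origin, so its Taylor series has no terms of degree less than $m$. Let $h$ be the term of degree $m$. In case (ii), the odd reflection of $w$ is harmonic near the origin, and its Taylor series has no terms of degree less than $m+1$. Let $h=0$. In both cases \eqref{eq:hyp} holds, by \eqref{eq:growth}. Since $I_\eps(w)\le0$ by \eqref{eq:sign}, Proposition~\ref{prop:liouville} applies.
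\end{proof}

\section{The representation formula}\label{sec:rep}

Subtracting Taylor polynomials from the Poisson kernel is a classical device. The particular cutoff in \eqref{eq:E} is chosen so that Proposition~\ref{prop:liouville} applies. Given $g$, we split
\begin{equation}\label{eq:split}
g=g_0+g_1,\qquad g_0=\frac{g}{1+|z|^b},\qquad g_1=|z|^bg_0 .
\end{equation}
Then $\cE_m[g]=w_0+w_1$, where
\begin{equation}\label{eq:w01}
w_0=\int_{\R^n}K(\cdot,z)\,g_0(z)\,dz,\qquad w_1=\int_{\R^n}(K-K_m)(\cdot,z)\,g_1(z)\,dz .
\end{equation}

\begin{lem}\label{lem:rep}
Let $g$ be continuous with $|g(z)|\le(1+|z|)^m$. The integrals \eqref{eq:w01} converge absolutely for $y\ne0$. The functions $w_0$ and $w_1$ are harmonic in $\{y\ne0\}$, extend continuously to the thin space with traces $g_0$ and $g_1$, and satisfy
\[
|w_0|\le C,\qquad|w_1(X)|\le C|X|^{m+\frac12}.
\]
Moreover, every $u\in\G_m$ satisfies \eqref{eq:rep} for exactly one $q_u\in\cQ_m$, and $u\mapsto q_u$ is continuous.
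\end{lem}

\begin{proof}
The statements on $w_0$ are standard, since $g_0$ is bounded and continuous. We have $K_m(\cdot,z)\in|y|\cQ_m$, and by homogeneity
\[
|K_m(X,z)|\le C\sum_{j=1}^m\frac{|X|^j}{|z|^{n+j}},\qquad\quad|(K-K_m)(X,z)|\le C\frac{|X|^{m+1}}{|z|^{n+m+1}}\quad\text{if }|z|\ge2|X| .
\]
Also $|g_1(z)|\le C|z|^{m+1/2}$ for all $z$. We integrate separately over $\{|z|<2|X|\}$, where we use $\int K\,dz=1$, and over its complement. This gives absolute convergence and the bound on $w_1$.

In a ball $B_R$, the contribution of $\{|z|<2R\}$ to $w_1$ is a Poisson integral minus an element of $|y|\cQ_m$. The contribution of $\{|z|\ge2R\}$ is harmonic in $B_R^+$, continuous in $B_R$, and zero on $B_R'$. So $w_1$ is harmonic off the thin space and has trace $g_1$.

If $u\in\G_m$, then $u-\cE_m[u(\cdot,0)]$ is harmonic in $\{y>0\}$, vanishes on the thin space, and is $O(|X|^{m+1/2})$ at infinity. Its odd reflection is thus a harmonic polynomial of degree at most $m$, that is, $-yq_u$ with $q_u\in\cQ_m$. Finally, let $u_k\to u$ in $\G_m$. By \eqref{eq:growth} and dominated convergence, $\cE_m[u_k(\cdot,0)]\to\cE_m[u(\cdot,0)]$ pointwise in $\{y\ne0\}$. Hence $q_{u_k}\to q_u$.
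\end{proof}

\begin{prop}\label{prop:inj}
If $u,v\in\G_m$ and $q_u=q_v$, then $u=v$.
\end{prop}

\begin{proof}
Let $w=u-v$ and $g=w(\cdot,0)$. Then $w=\cE_m[g]=w_0+w_1$, with the notation \eqref{eq:split}--\eqref{eq:w01}. We check that $w_1$ satisfies the hypotheses of Proposition~\ref{prop:liouville} with $h=0$.

The regularity estimate for solutions gives
\[
\|g_0\|_{C^{1,1/2}(B_1'(z))}\le C(1+|z|)^{m-b}\le C(1+|z|)^{-n-1}.
\]
Thus $g_0\in L^1\cap H^1(\R^n)$, and $w_0$ is $C^1$ in $\{y\ge0\}$ with bounded gradient. The function $f_0:=-\partial_yw_0(\cdot,0)=(-\Delta)^{1/2}g_0$ is bounded, and $\int g_0f_0\ge0$.

It follows that $w_1=w-w_0$ is $C^1$ in $\{y\ge0\}$ and, by \eqref{eq:growth}, satisfies \eqref{eq:hyp} for $|X|\ge1$. For $r\le1$, the function $w_1(r\,\cdot)$ is bounded by $Cr^{m+1/2}$ in $B_2^+$, and its trace has $C^{1,1/2}(B_2')$ norm at most $Cr^b$. The boundary gradient estimate for harmonic functions then gives \eqref{eq:hyp} for $|X|\le1$. By \eqref{eq:trace}, $w_1(x,0)=g_1(x)=o(|x|^m)$ at infinity.

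Since $g_1|x|^{-b}=g_0$, we have
\[
I_\eps(w_1)=-\int_{\R^n}g_0\,\partial_yw\,|x|^{-2\eps}\,dx-\int_{\R^n}g_0f_0\,|x|^{-2\eps}\,dx .
\]
The first term is nonpositive by \eqref{eq:sign}, because $g_0$ has the sign of $g$. The second tends to $-\int g_0f_0\le0$. By Proposition~\ref{prop:liouville}, $w_1\equiv0$. Hence $g=0$ and $w=\cE_m[0]=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:jets}}\label{sec:exist}

Let $\Pi$ be the orthogonal projection of $L^2(\partial B_1)$ onto $\cH_m$. If $v\in H^1(B_1)$ is even in $y$, comparison with its harmonic replacement shows that
\begin{equation}\label{eq:poincare}
\Pi v=0\quad\Longrightarrow\quad\int_{B_1}|\nabla v|^2\ge m\|v\|^2,
\end{equation}
with equality only if $v$ is an $m$-homogeneous harmonic polynomial. We first construct global solutions with prescribed projection.

\begin{lem}\label{lem:degree}
There is $\gamma\in[m-1,m]$, with $\gamma=m$ if $m$ is odd and $\gamma<m$ if $m$ is even, such that $\Pi$ maps $\cS_\gamma$ onto $\cH_m$. Moreover, $\|u\|\le C\|\Pi u\|$ for all $u\in\cS_\gamma$.
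\end{lem}

\begin{proof}
{\bf Step 1}. For $q\in\cQ_m$, let $u^q$ minimize the Dirichlet energy in $B_1$ among the functions that equal $-|y|q$ on $\partial B_1$ and are nonnegative on $B_1'$. This is a solution in $B_1$, and $u^{tq}=tu^q$ for $t\ge0$. The difference $u^q+|y|q$ is the projection of $|y|q$, for the Dirichlet product, onto a fixed closed convex cone of $H^1_0(B_1)$. So $q\mapsto u^q$ is continuous with values in $H^1(B_1)$.

The function $-|y|q$ is a competitor. In each half-ball it is a sum of homogeneous harmonic polynomials of degree at most $m$, odd in $y$. Hence, for $q\ne0$,
\[
N(1,u^q)\le N(1,-|y|q)\le m .
\]
If $N(1,u^q)=m$, then $u^q=-|y|q$ and $q$ is homogeneous of degree $m-1$. In particular $q(\cdot,0)\ge0$. For even $m$ this is impossible, since $q(\cdot,0)$ would be odd. By compactness of the unit sphere of $\cQ_m$ and monotonicity of the frequency, there is $\gamma$ as in the statement with
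\[
N(r,u^q)\le\gamma\qquad\text{for all }q\ne0,\ r\in(0,1].
\]

\smallskip\noindent{\bf Step 2}. We claim that a nonzero solution $v\in H^1(B_1)$ with $N(1,v)\le\gamma$ has $\Pi v\ne0$. Otherwise, by \eqref{eq:poincare}, $\gamma=m$ and $v$ is an $m$-homogeneous harmonic polynomial. Then $m$ is odd, so the nonnegative trace of $v$ vanishes. Being even and harmonic, $v$ is zero, a contradiction.

By compactness, the claim implies $\|u\|\le C\|\Pi u\|$ in $\cS_\gamma$.

\smallskip\noindent{\bf Step 3}. For $r\in(0,1]$, define $F_r:\cQ_m\to\cH_m$ by $F_r(q)=\Pi[u^q(r\,\cdot)]$. These maps are positively homogeneous and jointly continuous in $(r,q)$. By Steps 1 and 2, they vanish only at $q=0$. The map $F_1(q)=\Pi(-|y|q)$ is linear, hence an isomorphism, as both spaces have dimension $d$. So each $F_r/\|F_r\|$ has degree $\pm1$ as a map between unit spheres, and $F_r$ is onto.

Given $p\in\cH_m\setminus\{0\}$, we thus obtain for each $r$ a solution $v_r$ in $B_{1/r}$ with $N(\cdot,v_r)\le\gamma$ and $\Pi v_r=p$. Along a sequence $r\to0$, the functions $v_r/\|v_r\|$ converge to some $v\in\cS_\gamma$ with $\|v\|=1$. Then $\Pi v=\lim p/\|v_r\|$ is nonzero by Step 2, so it is a positive multiple of $p$. A positive multiple of $v$ is the desired solution.
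\end{proof}

We fix this $\gamma$, and note that $\cS_\gamma\subset\G_m$.

\begin{lem}\label{lem:jets}
For each $P$ as in Theorem~\ref{thm:jets} there is $u_P\in\cS_\gamma$ with $u_P(x,0)=P(x)+O(|x|^m)$ as $x\to0$, and $P\mapsto u_P$ is continuous. Moreover, $\G_m=\cS_\gamma$.
\end{lem}

For even $m$, the last assertion is a frequency gap below $m$. Such gaps were first proved in \cite{CSV20}.

\begin{proof}
{\bf Step 1}. We show that if $v\in\cS_\gamma$ and $\Pi v=1$, then $v\equiv1$. Let $w=v-1$ and consider, as in \cite{GP09}, the Weiss energy
\[
W(r)=r^{1-n-2m}\int_{B_r}|\nabla w|^2-m\,r^{-n-2m}\int_{\partial B_r}w^2 .
\]
Since $w\Delta w=-\Delta v$, we have $\int_{B_r}|\nabla w|^2=\int_{\partial B_r}w\,\partial_\nu w-2\int_{B_r'}f_v$. Together with \eqref{eq:rellich}, this gives
\[
W'(r)=2r^{-1-n-2m}\int_{\partial B_r}(X\cdot\nabla w-mw)^2+4m\,r^{-n-2m}\int_{B_r'}f_v\ \ge0 .
\]
By \eqref{eq:poincare}, $W(1)\ge0$. On the other hand, $N(r,v)\le m$ gives, for $r\ge1$,
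\[
W(r)\le2m\,r^{-n-2m}\int_{\partial B_r}v\le Cr^{-m}.
\]
So $W\equiv0$ on $[1,\infty)$. The formula for $W'$ shows that $f_v\equiv0$ and that $w$ is an $m$-homogeneous harmonic polynomial. By \eqref{eq:trace} its trace vanishes, and hence $w=0$.

\smallskip\noindent{\bf Step 2}. If $v_k\in\cS_\gamma$ and $\Pi v_k\to1$, then $\|v_k\|$ is bounded by Lemma~\ref{lem:degree}, and $v_k\to1$ by Step 1. So there is an open neighborhood $V$ of $1$ in $\cH_m$ such that every $v\in\cS_\gamma$ with $\Pi v\in V$ is positive on $\overline{B_1}$. Such a $v$ is harmonic in $B_1$, and therefore $\Pi v$ is its Taylor polynomial of degree $m-1$ at the origin.

By Lemma~\ref{lem:degree} and Corollary~\ref{cor:unique}, each $p\in V$ equals $\Pi v$ for exactly one $v\in\cS_\gamma$. This $v$ depends continuously on $p$, by uniqueness, compactness, and the bound $\|v\|\le C\|p\|$.

Given $P$, let $p\in\cH_m$ have trace $P$. For small $\rho>0$ we have $p(\rho\,\cdot)/P(0)\in V$, and the same $\rho$ works for all nearby $P$. If $v$ is the corresponding solution, we take $u_P=P(0)\,v(\cdot/\rho)$.

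\smallskip\noindent{\bf Step 3}. Let $u\in\G_m$. If $u$ is positive at some point of the thin space, then by Corollary~\ref{cor:unique} it is a translate of some $u_P$, and so $u\in\cS_\gamma$. Otherwise $u=-|y|q$ with $q\in\cQ_m$. For odd $m$ there is nothing to prove. For even $m$, the condition $u=o(|X|^m)$ gives $u=O(|X|^{m-1})$, and again $u\in\cS_\gamma$.
\end{proof}

We can now prove the two classification theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:rep} and Proposition~\ref{prop:inj}, the map $T(u)=q_u$ is well defined, continuous and injective. It is positively homogeneous, and $\{u\in\G_m:\|u\|=1\}$ is compact because $\G_m=\cS_\gamma$. Hence
\[
C^{-1}\|u\|\le\|q_u\|\le C\|u\| .
\]
So $T$ is proper, and it is a homeomorphism onto a closed subset of $\cQ_m$. It remains to show that it is onto.

Let $\mathcal C=\{q\in\cQ_m:q(\cdot,0)\ge0\}$. For $q\in\mathcal C$, the function $-|y|q$ belongs to $\G_m$ (for even $m$, the sign condition forces $\deg q\le m-2$), and $T(-|y|q)=q$. By injectivity, $q_u\in\mathcal C$ if and only if $u(\cdot,0)\equiv0$.

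Suppose that $q_u\notin\mathcal C$, and choose $x_0$ with $u(x_0,0)>0$. The map
\[
P\longmapsto T\big(u_P(\,\cdot-(x_0,0))\big)
\]
is continuous and injective from an open half-space of $\R^d$ to $\cQ_m\cong\R^d$. By Corollary~\ref{cor:unique}, its image contains $q_u$. By invariance of domain, $q_u$ is an interior point of $T(\G_m)$.

Thus $T(\G_m)\setminus\mathcal C$ is both open and closed in $\cQ_m\setminus\mathcal C$. It is nonempty, since it contains $T(1)$. The set $\cQ_m\setminus\mathcal C$ is star-shaped with respect to the constant $-1$, hence connected. Therefore $T$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Uniqueness is Corollary~\ref{cor:unique}, and the rest of (i) is Lemma~\ref{lem:jets}.

For (ii), consider the open set $U=\{u\in\G_m:f_u(0)>0\}$. For $u\in U$, let $J(u)$ be the Taylor polynomial of degree $m-1$ of $f_u$ at $0$. If $u_k\to u$ in $U$, then for large $k$ the functions $u_k$ vanish on a fixed thin ball around the origin. Their odd reflections are harmonic near the origin and converge smoothly there, so $J$ is continuous. It is also injective.

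By Theorem~\ref{thm:main}, $U$ is homeomorphic to an open subset of $\R^d$. By invariance of domain, $J$ is a homeomorphism onto an open set. This set contains $1=J(-|y|)$, and it is invariant under $P\mapsto cP(\rho\,\cdot)$ for all $c,\rho>0$. If $P(0)>0$, then $P(\rho\,\cdot)/P(0)\to1$ as $\rho\to0$, so $P\in J(U)$.

Finally, if $u\not\equiv0$, then $u>0$ or $f_u>0$ at some point of the thin space. After moving this point to the origin, $u$ falls under (i) or (ii).
\end{proof}

\section{Quadratic and cubic growth}\label{sec:low}

We start with the ellipsoidal solutions. They are known: see \cite{EY24} for quadratic growth and \cite{AJS21,Kit26} for cubic growth. We include a short derivation, because we need the formula \eqref{eq:hertz}.

Let $Q(x)=L(x)-x\cdot Ax$ be positive somewhere, with $L$ affine and $A$ symmetric and positive definite. For $e\in\Sph^{n-1}$, let $|e|_A=\sqrt{e\cdot Ae}$ and
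\[
M_e(x):=\max_{t\in\R}Q(x+te)=Q(x)+\frac{(e\cdot\nabla Q(x))^2}{4|e|_A^2}.
\]
This is a concave polynomial of degree at most two, and $M_e\ge Q$. Below, $c$ denotes positive constants depending only on $n$.

\begin{lem}\label{lem:ellipsoid}
For such $Q$, the following hold.
\begin{enumerate}[(i)]
\item There is $u\in\cS_2$ with $f_u=\sqrt{Q_+}$ and
\begin{equation}\label{eq:hertz}
u(x,0)=c\int_{\Sph^{n-1}}\frac{(M_e(x))_-}{|e|_A}\,de .
\end{equation}
In particular, $u(\cdot,0)$ is convex.
\item There is $u\in\G_3$ with $u(\cdot,0)=Q_+^{3/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Along a line, $Q(x+te)=M_e(x)-|e|_A^2(t-t_0)^2$ for some $t_0$. Polar coordinates centered at $x$ give, for $k=1,2$,
\begin{equation}\label{eq:riesz}
\int_{\R^n}\frac{Q_+^{k-\frac12}(z)}{|x-z|^{n-1}}\,dz=\frac12\int_{\Sph^{n-1}}\int_\R Q_+^{k-\frac12}(x+te)\,dt\,de=c\int_{\Sph^{n-1}}\frac{(M_e(x))_+^k}{|e|_A}\,de .
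\end{equation}

(i) Let $v$ be the Newtonian potential in $\R^{n+1}$ with $-\Delta v=2\sqrt{Q_+}\,\delta_{\{y=0\}}$. By \eqref{eq:riesz}, its trace is $c\int(M_e)_+|e|_A^{-1}de$. Subtract the even harmonic polynomial with trace $c\int M_e|e|_A^{-1}de$. The result has trace \eqref{eq:hertz}, which is nonnegative and vanishes on $\{Q\ge0\}$. So it is a solution.

(ii) Let $v$ be the Poisson integral of $Q_+^{3/2}$. Since $(-\Delta)^{1/2}=-\Delta\circ(-\Delta)^{-1/2}$, \eqref{eq:riesz} gives
\[
-\partial_yv(\cdot,0)=-c\,\Delta\int_{\Sph^{n-1}}\frac{M_e^2}{|e|_A}\,de+c\,\Delta\int_{\Sph^{n-1}}\frac{(M_e)_-^2}{|e|_A}\,de .
\]
The first term is a quadratic polynomial, which we write as $-q(\cdot,0)$ with $q\in\cQ_3$. The second is nonnegative, because $(M_e)_-^2$ is convex, and it vanishes on $\{Q>0\}$. So $u=v-|y|q$ is a solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
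Let $Q$ be concave, of degree at most two, and positive at some point, say at $0$. For $\eps>0$, apply Lemma~\ref{lem:ellipsoid}(ii) to $Q-\eps|x|^2$. By the continuity in Theorem~\ref{thm:jets}(i), these solutions converge as $\eps\to0$ to an element of $\G_3$ with trace $Q_+^{3/2}$.

Given $u$ as in the statement, let $Q$ be the second-order Taylor polynomial of $u(\cdot,0)^{2/3}$ at the given point. Then $Q$ is concave, and by Theorem~\ref{thm:jets}(i), $u$ is the solution just constructed.

If the positivity set has a bounded component, the hypothesis holds at a maximum point of $u(\cdot,0)$ in that component. The convex set $\{Q>0\}$ must then be that component. Being bounded, it is an ellipsoid.
\end{proof}

For Theorem~\ref{thm:quad} we match a given solution with an explicit one. This is also the strategy of \cite{EFW25}. Here the comparison is made with Corollary~\ref{cor:unique}.

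\begin{proof}[Proof of Theorem~\ref{thm:quad}]
{\bf Step 1}. We construct the solutions satisfying \eqref{eq:quad}. Let $Q$ be concave and of degree at most two, with $Q(0)>0$. Let $u\in\G_3$ be given by Theorem~\ref{thm:jets}(ii) for the second-order Taylor polynomial of $\sqrt Q$. It depends continuously on $Q$, and it is the only possible solution in $\cS_2$ with $f_u=\sqrt{Q_+}$.

If $Q$ is strictly concave, $u$ is the solution of Lemma~\ref{lem:ellipsoid}(i). In general we approximate $Q$ by $Q-\eps|x|^2$, and obtain that $u\in\cS_2$, that $f_u=\sqrt{Q_+}$, and that $u(\cdot,0)$ is convex.

So $\Lambda(u)$ is a closed convex set containing $\{Q\ge0\}$. If it were larger, it would contain an open set on which $Q<0$. Both $u$ and $f_u$ would vanish there, which is impossible. Thus \eqref{eq:quad} holds.

\smallskip\noindent{\bf Step 2}. We recall why every $u\in\cS_2$ has a unique blow-down (compare \cite{GP09,FRS20}). Let $\phi$ be a $2$-homogeneous harmonic polynomial, even in $y$. By Green's identity,
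\[
\frac{d}{dr}\int_{\partial B_1}r^{-2}u(r\,\cdot)\,\phi=-2r^{-n-4}\int_{B_r'}f_u\,\phi .
\]
If $\phi\ge0$ on the thin space, the integral being differentiated is monotone and bounded for $r\ge1$, so it converges as $r\to\infty$. Such $\phi$ span all the even $2$-homogeneous harmonic polynomials. By Lemma~\ref{lem:blowdown}, $r^{-2}u(r\,\cdot)$ therefore converges to a $2$-homogeneous harmonic polynomial $p_u$, nonnegative on the thin space, and
\begin{equation}\label{eq:moment}
\int_{\partial B_1}p_u\,\phi=\int_{\partial B_1}u\,\phi-\frac2{n+3}\int_{\R^n}\frac{f_u\,\phi}{\max\{1,|x|\}^{n+3}}\,dx .
\end{equation}

\smallskip\noindent{\bf Step 3}. Fix an affine function $L$ with $L(0)>0$. For a symmetric matrix $A\ge0$, let $u_A$ be the solution of Step 1 for $Q=L-x\cdot Ax$. Define the symmetric matrix $\Theta(A)\ge0$ by $p_{u_A}(x,0)=x\cdot\Theta(A)x$. We claim that $\Theta$ maps the closed cone $\{A\ge0\}$ onto itself. This follows from four properties.

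First, $\Theta$ is continuous. Indeed, $f_{u_A}\le\sqrt{L_+}\le C(1+|x|)^{1/2}$, so dominated convergence applies in \eqref{eq:moment}.

Second, $\Theta$ is injective. If $\Theta(A)=\Theta(A')$, then $u_A-u_{A'}=o(|X|^2)$ at infinity, while $f_{u_A}-f_{u_{A'}}=O(|x|^2)$ at the origin. Corollary~\ref{cor:unique}(ii) with $m=2$ gives $u_A=u_{A'}$, and so $A=A'$.

Third, $\Theta$ is proper. For $A>0$, \eqref{eq:hertz} gives
\[
\Theta(A)=c\int_{\Sph^{n-1}}\Big(\frac{A}{|e|_A}-\frac{Ae\otimes Ae}{|e|_A^3}\Big)de .
\]
The integrand is the Hessian of the $1$-homogeneous function $|\cdot|_A$. Integrating its Laplacian over the sphere, we find
\[
\operatorname{tr}\Theta(A)=c\,(n-1)\int_{\Sph^{n-1}}|e|_A\,de\ge c'|A|^{1/2},
\]
with $c'>0$. By continuity, this holds for all $A\ge0$.

Fourth, if $A$ is singular, then so is $\Theta(A)$. Indeed, $\Lambda(u_A)=\{Q\ge0\}$ then contains a ray from the origin, and $p_{u_A}$ vanishes on it.

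By the first two properties and invariance of domain, the image of the open cone $\{A>0\}$ is open, and so it lies in the open cone. By the last two properties, it is relatively closed there. Hence it is the whole open cone. The claim follows by properness.

\smallskip\noindent{\bf Step 4}. Let $u\in\cS_2$. If $f_u\equiv0$, then $u$ is a harmonic polynomial of degree at most two that is nonnegative on the thin space. Its contact set is empty or an affine subspace.

Otherwise we may assume that $f_u(0)>0$. Let $L$ be the first-order Taylor polynomial of $f_u^2$ at $0$. By Step 3, there is $A\ge0$ with $p_{u_A}=p_u$. Then $u-u_A=o(|X|^2)$ at infinity, and $f_u-f_{u_A}=O(|x|^2)$ at the origin. Corollary~\ref{cor:unique}(ii) with $m=2$ gives $u=u_A$, so \eqref{eq:quad} holds. The list of contact sets follows by putting the concave polynomial $Q$ in normal form.
\end{proof}

\end{document}
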